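\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\X}{\ell_\infty/c_0}
\newcommand{\e}{\varepsilon}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\cyl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Null}{Null}

\begin{document}

\title{A lifting theorem for operators on the Banach space $\ell_\infty/c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that under the Open Coloring Axiom every bounded linear operator on $\X$ is, in a unique way, the sum of an operator induced by a matrix and an operator which vanishes on $\ell_\infty(A)/c_0(A)$ for all $A$ in a nonmeager ideal. In particular, every injective operator is locally a nonzero multiple of an operator induced by a bijection. Koszmider and Rodr\'iguez-Porras obtained the latter conclusion for automorphisms without funnels, assuming also Martin's Axiom. Our theorem solves several of their problems. It also implies that every copy of $\X$ in $\X$ contains a complemented copy, that the algebra of operators on $\X$ has a unique maximal ideal, whose quotient is the Calkin algebra of $c_0$, and that $\ell_\infty(\X)$ does not embed into $\X$.
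\end{abstract}

\maketitle

\section{Introduction}

Under forcing axioms the endomorphisms of the Boolean algebra $\wp(\N)/\mathit{Fin}$ have a simple description. Veli\v ckovi\'c \cite{V} deduced the triviality of all its automorphisms from Todorcevic's Open Coloring Axiom (OCA) and Martin's Axiom (MA). Under the same assumptions Farah \cite{F} decomposed every endomorphism into a part induced by a function on the integers and a part with a large kernel. De Bondt, Farah and Vignati \cite{DFV} obtained such a decomposition, with a nonmeager kernel, from OCA alone.

Koszmider and Rodr\'iguez-Porras \cite{KR} asked whether there is a parallel theory for the Banach space $\X\equiv C(\N^*)$. We recall their terminology, writing $P_A$ for the operator of multiplication by $\chi_A$ on $\X$.

\begin{definition}
Let $T$ be an operator on $\X$. All subsets of $\N$ in this definition are infinite.
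\begin{enumerate}
\item $T$ is a matrix operator if it is induced by the matrix of an operator on $c_0$.
\item $T$ is locally null if every $A$ has a subset $A_1$ with $TP_{A_1}=0$.
\item $T$ is trivial on $(A,B)$ if there are a bijection $\sigma:B\to A$ and a real $r\ne0$ such that $T[f]$ is represented on $B$ by $rf\circ\sigma$ whenever $f$ is supported by $A$.
\item $T$ is somewhere trivial if it is trivial on some $(A,B)$. It is right-locally (left-locally) trivial if such an $A$ (such a $B$) can be found inside any given set.
\end{enumerate}
\end{definition}

The main result of \cite{KR}, Theorem 6.4, says that under OCA+MA automorphisms without funnels are right-locally trivial, and automorphisms without fountains are left-locally trivial. Funnels and fountains, recalled in Section \ref{sec:applications}, are obstacles to extracting a continuous map from the operator. In their absence Farah's theorem can be applied to that map. We prove a lifting theorem for the operators themselves.

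\begin{definition}
Put $\Null(S)=\{A\subseteq\N:SP_A=0\}$. An operator $S$ on $\X$ is negligible if the ideal $\Null(S)$ is nonmeager in $\wp(\N)$.
\end{definition}

\begin{theorem}[OCA]\label{main}
Every operator $T$ on $\X$ has a unique decomposition $T=M+S$, where $M$ is a matrix operator and $S$ is negligible. Moreover, $\|M\|\le\|T\|$.
\end{theorem}

Negligible operators are locally null, so this answers Problem 7.1 of \cite{KR}, which was posed for automorphisms. The summand $S$ cannot be omitted, even for automorphisms, and the conclusion fails under the continuum hypothesis (see Theorems 4.16 and 6.9 of \cite{KR}). Among the consequences are the following.
\begin{itemize}
\item (OCA) An operator $T$ is right-locally trivial if, and only if, $TP_A\neq0$ for all infinite $A$ (\ref{trivial}). This covers all isomorphic embeddings and answers Problems 7.2 and 7.4 of \cite{KR}.
\item (OCA) An automorphism is left-locally trivial if, and only if, it has no fountain (\ref{trivial}). In ZFC there is an automorphism with both a fountain and a funnel (\ref{example}).
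\item (OCA) The negligible operators form the unique maximal ideal of operators on $\X$, and every copy of $\X$ in $\X$ contains a complemented copy (\ref{ideal}). The latter gives the consistency asked for in Problem 7.9 of \cite{KR}.
\item (OCA) $\ell_\infty(\X)$ does not embed isomorphically into $\X$ (\ref{sum}).
\item (OCA+MA) An operator is negligible if, and only if, it fixes no copy of $c_0(\omega_1)$ (\ref{ma}).
\end{itemize}
Problems 7.5--7.7 of \cite{KR} are answered in \ref{funnels} and \ref{extension}. The nonembeddability of $\ell_\infty(\X)$ was proved in the Cohen model by Brech and Koszmider \cite{BK}. Dow \cite{D} showed under the Proper Forcing Axiom that the natural quotient map from $\X$ onto $\ell_\infty(\X)$ has no bounded linear right inverse.

The closest earlier lifting theorems for metric structures are those of McKenney and Vignati \cite{MV} and of De Bondt and Vignati \cite{DV}. They concern maps which respect coordinates: the restriction of the argument to a set determines the restriction of the value to a corresponding set. A general operator need not have this property. Our substitute for it is the observation that along a sufficiently long chain $C_0\supseteq\dots\supseteq C_q$, any \emph{two} of the measures representing $T$ are both small on one of the differences $C_{j-1}\setminus C_j$. We apply a version of Veli\v ckovi\'c's coloring once for each link of the chain, and then pass from approximation at pairs of points to uniform approximation.

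Section \ref{sec:matrices} collects facts about matrices. In Section \ref{sec:approx} we show in ZFC that countably many continuous approximations of an operator yield a matrix. Section \ref{sec:local} produces local liftings, and Section \ref{sec:global} glues them and proves Theorem \ref{main}. Section \ref{sec:applications} contains the applications and Section \ref{sec:problems} some open problems.

Notation and conventions:
\begin{itemize}
\item Scalars are real, operators are linear and bounded, and $[f]$ is the class of $f\in\ell_\infty$ in $\X$. We identify $[f]$ with the corresponding $f^*\in C(\N^*)$.
\item For an operator $T$ on $\X$ and $y\in\N^*$, the Radon measure $\mu_y$ is given by $\int h\,d\mu_y=(Th)(y)$. Thus $\|P_BTP_A\|=\sup_{y\in B^*}|\mu_y|(A^*)$, and $y\mapsto|\mu_y|(A^*)$ is lower semicontinuous.
\item $n=\{0,\dots,n-1\}$, and $\cyl s$ is the set of elements of $2^\N$ extending a finite sequence $s$.
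\item Ideals on $\N$ contain the finite sets and may be improper.
\item OCA says that a graph on a separable metrizable space whose edge relation is open either has an uncountable clique or is a countable union of independent sets. It implies $\mathfrak b>\omega_1$ \cite{T}.
\end{itemize}

\section{Matrix operators and negligible operators}\label{sec:matrices}

\subsection{Matrices and bands}
By a matrix we mean a real matrix $R=(r_{ij})_{i,j\in\N}$ whose rows $r_i$ form a bounded sequence in $\ell_1$. Rows are always measured in the $\ell_1$-norm, and we put
$$\|R\|_*=\limsup_i\|r_i\|.$$
If all columns are in $c_0$, then $R$ is a $c_0$-matrix. These are exactly the matrices of operators on $c_0$. We write $[R]$ for the induced operator on $\X$ and $\MM$ for the algebra of all such operators.

For $W\subseteq\N^2$, the matrix $R|W$ is obtained by replacing the entries outside $W$ with zeros. A \emph{band} is a subset of $\N^2$ whose horizontal and vertical sections are all finite. If $W$ is a band, then $R|W$ is a $c_0$-matrix.

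\begin{lemma}\label{bands}
\begin{enumerate}
\item For each $c_0$-matrix $R$ there is a band $W$ such that $\|R-R|W\|_*=0$.
\item Every band is included in one of the form $\bigcup_nI_n\times\hat I_n$, where $(I_n)$ is a partition of $\N$ into consecutive finite intervals, $\hat I_n=I_{n-1}\cup I_n\cup I_{n+1}$ and $I_{-1}=\emptyset$.
\item Fewer than $\mathfrak b$ bands are always almost included in a single band.
\item Suppose that $R$ is a matrix and $\limsup_i\|r_i|[n_0,n)\|\le c$ for all $n>n_0$. Then $R=R_0+R_1+R_2$, where $R_0=R|(\N\times n_0)$, $\|R_1\|_*\le c$, and $R_2$ is a $c_0$-matrix.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) take $W=\{(i,j):l(i)\le j\le u(i)\}$, where $l$ tends to infinity slowly enough and $u$ fast enough. For (2) choose $I_{n+1}$ so that the sections of the band at points of $I_0\cup\dots\cup I_n$ lie in $I_0\cup\dots\cup I_{n+1}$. For (3) note that each band is included in a band of the form $\{(i,j):\max(i,j)\le h(\min(i,j))\}$, and dominate the functions $h$. For (4) let $l(i)\ge n_0$ tend to infinity so slowly that $\limsup_i\|r_i|[n_0,l(i))\|\le c$, and cut the $i$-th row at $n_0$ and $l(i)$.
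\end{proof}

\subsection{Nonmeager ideals}
We will use without further mention the theorem of Jalali-Naini and Talagrand (\cite{Ta}; see \cite[\S3.10]{F}): an ideal is nonmeager if, and only if, every sequence of pairwise disjoint finite sets has an infinite subsequence whose union is in the ideal. By diagonalization, a countable intersection of nonmeager ideals is nonmeager.

\begin{lemma}\label{hump}
Let $R$ be a $c_0$-matrix. There are $i_0<i_1<\dots$ and pairwise disjoint finite sets $H_n$ with
$$\|r_{i_n}|H_n\|\to\|R\|_*,\qquad \|r_{i_n}|(\N\setminus H_n)\|\to0.$$
We have $\|[R]\|=\|R\|_*$, and every nonmeager ideal contains a set $A$ such that $\|[R]P_A\|=\|[R]\|$.
\end{lemma}
\begin{proof}
Take $W$ as in \ref{bands}(1). Choose rows whose norms tend to $\|R\|_*$ and pass to a subsequence along which the sections $H_n$ of $W$ are disjoint. Clearly $\|[R]\|\le\|R\|_*$. If $A$ is the union of infinitely many $H_n$, testing on the function equal to $\operatorname{sgn}r_{i_n}$ on each of them gives $\|[R]P_A\|\ge\|R\|_*$.
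\end{proof}

Since $\|R\|_*$ is the essential norm of $R$ on $c_0$, the algebra $\MM$ is isometrically isomorphic to the Calkin algebra $\mathcal B(c_0)/\mathcal K(c_0)$. In particular it is closed. Let $\NN$ be the set of negligible operators.

\begin{lemma}\label{negligible}
$\NN$ is a closed left ideal. If $M\in\MM$ and $S\in\NN$, then $SM\in\NN$ and $\|M\|\le\|M+S\|$.
\end{lemma}
\begin{proof}
The first assertion follows from the remark on intersections, and the inequality from \ref{hump}. Write $M=[R]$ with $R$ supported by a band $W$. Given disjoint finite sets $H_n$, put $H_n'=\{i:(i,j)\in W\text{ for some }j\in H_n\}$. These sets are finite and each integer belongs to finitely many of them. So along some subsequence they are disjoint and have union $B\in\Null(S)$. For the union $A$ of the corresponding $H_n$ we get $SMP_A=SP_BMP_A=0$.
\end{proof}

\section{Operators with countably many continuous approximations}\label{sec:approx}

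\begin{definition}
A map $F:\{0,1,2\}^\N\to\ell_\infty$ is simple if its range is bounded and each coordinate $F(f)(i)$ depends on only finitely many coordinates of $f$. An operator $T$ on $\X$ is $\delta$-approximable if there is a countable family $\F$ of simple maps such that for every $f\in\{0,1,2\}^\N$ some $F\in\F$ satisfies $\|T[f]-[F(f)]\|<\delta$.
\end{definition}

As in \cite{F}, the passage from continuous to algebraic liftings rests on a stability theorem. We need two classical results.
\begin{itemize}
\item (Kalton and Roberts \cite{KaR}) Suppose that $\phi$ is a real function on an algebra of sets, $\phi(\emptyset)=0$, and $|\phi(B\cup B')-\phi(B)-\phi(B')|\le\eta$ for disjoint $B,B'$. Then $\phi$ is uniformly within $45\eta$ of a finitely additive function.
\item (Rosenthal \cite{R}) Suppose that $(\nu_n)$ is a bounded sequence in $\ell_\infty^*$, the sets $B_n\subseteq\N$ are pairwise disjoint, and $\eta>0$. Then there is an infinite $L$ such that $|\nu_n|(\bigcup_{k\in L\setminus\{n\}}B_k)<\eta$ for all $n\in L$.
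\end{itemize}

\begin{proposition}\label{stability}
If $T$ is $\delta$-approximable, then there is $M\in\MM$ such that in any family of pairwise almost disjoint sets all but finitely many members $A$ satisfy $\|(T-M)P_A\|\le4350\,\delta$.
\end{proposition}
\begin{proof}
Fix a linear, possibly unbounded, map $\Phi:\ell_\infty\to\ell_\infty$ with $[\Phi f]=T[f]$. Close $\F$ under adding finitely supported rational vectors. Then for each $f\in\{0,1,2\}^\N$ there is $F\in\F$ with $\|\Phi f-F(f)\|\le\delta$ in the supremum norm. By the Baire category theorem we can fix $F\in\F$ and $s_0$ such that
$$Y=\{f\in2^\N:\|\Phi f-F(f)\|\le\delta\}$$
is nonmeager in every nonempty open subset of $\cyl{s_0}$.

For every $s\supseteq s_0$ and $g\in2^\N$ there are $G\in\F$ and $t\supseteq s$ such that
\begin{equation}\label{translate}
\|G(f+g)-F(f)-\Phi g\|\le2\delta\quad\text{for all }f\in\cyl t.
\end{equation}
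Indeed, for some $G$ the set of $f\in Y\cap\cyl s$ with $\|G(f+g)-\Phi(f+g)\|\le\delta$ is nonmeager, hence dense in some $\cyl t\subseteq\cyl s$. The inequality holds for these $f$ and extends to $\cyl t$ by coordinatewise continuity.

\textsc{Claim 1:} There are $s\supseteq s_0$ and a matrix $R$ such that
$$\|F(f)-F(f')-R(f-f')\|\le720\delta\quad\text{for all }f,f'\in\cyl s.$$

There are $G$ and $s\supseteq s_0$ such that the set of $g$ satisfying \eqref{translate} with $t=s$ is dense in some $\cyl u$. Extending $s$ or $u$, assume that both have length $n$. By subtraction and continuity,
$$\|G(f+g)-G(f'+g)-F(f)+F(f')\|\le4\delta\quad(f,f'\in\cyl s,\ g\in\cyl u).$$
Extend $s$ and $u$ by zeros and put $\phi(B)=F(s+\chi_B)-F(s)$ for $B\subseteq[n,\infty)$. For disjoint $B,B'$ apply the last inequality with $(f,f',g)$ equal to
$$(s+\chi_{B\cup B'},\ s+\chi_{B'},\ u)\quad\text{and}\quad(s+\chi_B,\ s,\ u+\chi_{B'}).$$
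The terms involving $G$ are the same in both cases, so $\|\phi(B\cup B')-\phi(B)-\phi(B')\|\le8\delta$. Each coordinate of $\phi(B)$ depends only on the trace of $B$ on a finite set. The Kalton--Roberts theorem therefore gives finitely supported rows $r_i$ with $|\phi(B)(i)-\sum_{j\in B}r_{ij}|\le360\delta$ for $B\subseteq[n,\infty)$, and $r_{ij}=0$ for $j<n$. They are bounded in $\ell_1$ because $F$ is bounded. This proves the claim.

Define $V:\ell_\infty\to\X$ by $Vf=T[f]-[Rf]$.

\textsc{Claim 2:} The image of $2^\N$ under $V$ is a countable union of sets of diameter at most $724\delta$.

For each $g\in2^\N$ choose $G$ and $t\supseteq s$ as in \eqref{translate}, with $s$ from Claim 1. Suppose that $g$ and $g'$ have the same $G$ and $t$ and agree below $|t|$. Let $f,f'\in\cyl t$ agree from $|t|$ on with $g'$ and $g$, respectively. Then $f+g=f'+g'$, so $\Phi(g-g')$ is within $4\delta$ of $F(f')-F(f)$. The latter is within $720\delta$ of $R(f'-f)=R(g-g')$. This proves the claim.

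\textsc{Claim 3:} Let $\theta=725\delta$. There is no infinite sequence of pairwise disjoint sets $B_n$ with $\|V\chi_{B_n}\|>\theta$.

Otherwise take norm one functionals $\psi_n$ with $\psi_n(V\chi_{B_n})>\theta$ and apply Rosenthal's lemma to $\nu_n=\psi_n\circ V$ and $\eta=\delta$. The characteristic functions of the sets $\bigcup_{n\in L'}B_n$, for $L'\subseteq L$, have images at mutual distances greater than $724\delta$. This contradicts Claim 2.

By Claim 3 there is $n_0$ such that $\|V\chi_b\|\le\theta$ for all finite $b\subseteq[n_0,\infty)$. As $V\chi_b=-[R\chi_b]$, Lemma \ref{bands}(4) applies with $c=2\theta$. For $M=[R_2]$ we obtain
$$\|(T-M)[\chi_B]\|\le\|V\chi_B\|+2\theta\quad\text{for all }B\subseteq[n_0,\infty).$$
Suppose that $\|(T-M)P_{A_n}\|>6\theta$ for an infinite sequence of almost disjoint sets $A_n$. Then there are $B_n\subseteq A_n$ with $\|(T-M)[\chi_{B_n}]\|>3\theta$. Removing finite sets, we make them pairwise disjoint subsets of $[n_0,\infty)$, contrary to Claim 3.
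\end{proof}

\section{Local liftings under OCA}\label{sec:local}

An \emph{$m$-system} is a family of pairwise disjoint finite, possibly empty, sets $J_s\subseteq\N$, indexed by the $m$-tuples $s=(s_1,\dots,s_m)$ of finite binary sequences of equal length. For $j\le m$ and $x_1,\dots,x_j\in2^\N$ put
$$A(x_1,\dots,x_j)=\bigcup\{J_s:s_1\subseteq x_1,\dots,s_j\subseteq x_j\}.$$
Distinct $j$-tuples give almost disjoint sets.

The next proof follows the scheme of \cite[Lemma 2.2]{V}. The difference is that each vertex carries a set $E$ of coordinates on which $T$ nearly ignores the complement of a given set.

\begin{lemma}[OCA]\label{coloring}
Let $\|T\|\le1$, $\eta>0$ and $q\ge1$, and fix a $1$-system with union $C$. For all but countably many $x\in2^\N$ there are a partition $A(x)=B_0\cup\dots\cup B_{q-1}$ and a countable family $\F$ of simple maps with the following property. If $r<q$, $a=A(x)\setminus B_r$, $f\in\{0,1,2\}^\N$ vanishes off $a$, and $\|P_ETP_{C\setminus a}\|\le\eta$, then
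$$\|P_E(T[f]-[F(f)])\|\le6\eta\quad\text{for some }F\in\F.$$
\end{lemma}
\begin{proof}
For $f\in\{0,1,2\}^\N$ choose a representative $\Phi(f)\in[-2,2]^\N$ of $T[f]$. Let $\mathcal X$ consist of all $(x,a,f,E)$ such that $a\subseteq A(x)$, $f$ vanishes off $a$, and $\|P_ETP_{C\setminus a}\|\le\eta$. Give $\mathcal X$ the product topology of the tuples $(x,a,f,E,\Phi(f))$. Join $(x,a,f,E)$ and $(x',a',f',E')$ if
\begin{enumerate}
\item $x\ne x'$, and $f$ and $f'$ agree on $a\cap a'$;
\item $|\Phi(f)(i)-\Phi(f')(i)|>6\eta$ for some $i\in E\cap E'$.
\end{enumerate}
The graph is open, since $A(x)\cap A(x')$ is finite and locally constant for $x\neq x'$.

Suppose that there is an uncountable clique. By (1) there is $g\in\{0,1,2\}^\N$, vanishing off $C$, such that $g|a=f|a$ for every member $(x,a,f,E)$ of the clique. Then $\|P_ET[g-f]\|\le2\eta$, so for some $n$ we have $|\Phi(g)(i)-\Phi(f)(i)|\le3\eta$ for all $i\in E\setminus n$. Uncountably many members have the same $n$, and for two of them the vectors $\Phi(f)|n$ are within $\eta$ of each other. These two violate (2).

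Thus $\mathcal X$ is the union of independent sets $\mathcal X_k$, $k\in\N$. Choose finite sets $\mathcal D_{k,n}\subseteq\mathcal X_k$ realizing all the triples $(a\cap n,f|n,E\cap n)$ which occur in $\mathcal X_k$. Let $x$ differ from the first coordinates of all members of all $\mathcal D_{k,n}$. Choose $0=n_0<n_1<\dots$ so that $A(x)\cap A(x')\subseteq n_{l+1}$ whenever $x'$ is the first coordinate of a member of $\mathcal D_{k,n_l}$ with $k\le l$. Put
$$B_r=A(x)\cap\bigcup\{[n_l,n_{l+1}):l\equiv r\pmod q\}.$$

Fix $k$ and $r$, and let $a=A(x)\setminus B_r$. To define $F_{k,r}(f)(i)$, take the least $l\ge k$ with $l\equiv r\pmod q$ and $n_l>i$. In a fixed ordering of $\mathcal D_{k,n_l}$, look for the first $(x',a',f',E')$ such that
$$a'\cap n_l=a\cap n_l,\qquad f'|n_l=f|n_l,\qquad i\in E'.$$
Put $F_{k,r}(f)(i)=\Phi(f')(i)$, or $0$ if there is no such tuple. The map $F_{k,r}$ is simple.

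If $f$ and $E$ are as in the statement, then $(x,a,f,E)\in\mathcal X_k$ for some $k$. For $i\in E$ the tuple sought above exists. As $a$ misses $[n_l,n_{l+1})$, we have $a\cap a'\subseteq n_l$, so (1) holds. Hence (2) fails, and $|\Phi(f)(i)-F_{k,r}(f)(i)|\le6\eta$.
\end{proof}

\begin{theorem}[OCA]\label{local}
For every $\e>0$ there is $m$ with the following property. For every operator $T$ on $\X$ with $\|T\|\le1$, every $m$-system and every uncountable $Z\subseteq2^\N$, there are $x\in Z^m$ and $M\in\MM$ such that $\|TP_{A(x)}-M\|\le\e$.
\end{theorem}
\begin{proof}
Take $q$ so large that $\eta=4/q$ satisfies $4350\cdot9\eta\le\e$, and let $m=q+1$. Let $C_0$ be the union of the system. We choose $x_1,\dots,x_q\in Z$ recursively and write $C_j=A(x_1,\dots,x_j)$. At step $j$ the sets
$$J'_t=\bigcup\{J_s:s_i\subseteq x_i\text{ for }i<j,\ s_j=t\}$$
form a $1$-system with union $C_{j-1}$. Lemma \ref{coloring} gives $x_j\in Z$, a partition $(B_{j,r})_{r<q}$ of $C_j$ and a family $\F_j$. Let $\mathcal G$ be the countable family of simple maps
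$$f\mapsto F(f\chi_{C_q\setminus B_{j,r}})\qquad(1\le j\le q,\ r<q,\ F\in\F_j).$$
Fix $f\in\{0,1,2\}^\N$ and put $h=TP_{C_q}[f]\in C(\N^*)$.

\textsc{Claim:} For all $y,y'\in\N^*$ there is $G\in\mathcal G$ such that $|h-G(f)^*|\le8\eta$ at both $y$ and $y'$.

Consider
$$D_{j,r}=(C_{j-1}\setminus C_j)\cup B_{j,r},\qquad K_{j,r}=\{z\in\N^*:|\mu_z|(D_{j,r}^*)\le\eta\}.$$
The finitely many sets $K_{j,r}$ are closed, so the complement $U$ of the union of their boundaries is dense. Assume first that $y,y'\in U$. The measure $\lambda=|\mu_y|+|\mu_{y'}|$ has mass at most $2$. Hence there is $j$ with $\lambda((C_{j-1}\setminus C_j)^*)\le2/q$, and then there is $r$ with $\lambda(B_{j,r}^*)\le2/q$. Both points belong to $K_{j,r}$, and so to its interior. Choose $E$ with $y,y'\in E^*\subseteq K_{j,r}$.

For $a=C_j\setminus B_{j,r}$ we have $C_{j-1}\setminus a=D_{j,r}$, so $\|P_ETP_{C_{j-1}\setminus a}\|\le\eta$. The function $f'=f\chi_{C_q\setminus B_{j,r}}$ vanishes off $a$. Thus for some $F\in\F_j$ the function $F(f')^*$ is within $6\eta$ of $T[f']$ on $E^*$. Since $f\chi_{C_q}-f'$ is supported by $D_{j,r}$, the function $T[f']$ is within $2\eta$ of $h$ on $E^*$. This proves the claim for points of $U$.

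For arbitrary $y$, the points at which $h$ and all $G(f)^*$, $G\in\mathcal G$, have the same values as at $y$ form a nonempty $G_\delta$ set. In $\N^*$ such a set has nonempty interior, so it meets $U$. We may therefore replace $y$, and likewise $y'$, by a point of $U$. The claim follows.

Now we use the lattice argument from the Stone--Weierstrass theorem. For each $y$, the claim and compactness give a maximum $H_y$ of finitely many members of $\mathcal G$ such that $H_y(f)^*>h-9\eta$ everywhere and $H_y(f)^*<h+9\eta$ near $y$. By compactness again, a minimum $H$ of finitely many $H_y$ satisfies $\|h-[H(f)]\|<9\eta$. The lattice generated by $\mathcal G$ under coordinatewise maxima and minima is a countable family of simple maps, and it does not depend on $f$. So $TP_{C_q}$ is $9\eta$-approximable.

Finally, apply Proposition \ref{stability} to $TP_{C_q}$ and the almost disjoint subsets $A(x_1,\dots,x_q,z)$ of $C_q$, where $z\in Z$.
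\end{proof}

\begin{corollary}[OCA]\label{nonmeager}
For every operator $T$ on $\X$ the ideal $\{A\subseteq\N:TP_A\in\MM\}$ is nonmeager.
\end{corollary}
\begin{proof}
Assume $\|T\|\le1$ and let $H_n$ be pairwise disjoint finite sets. Any infinite subsequence can be reindexed as an $m$-system, for any $m$. So \ref{local} gives infinite sets $L_1\supseteq L_2\supseteq\dots$ such that $TP_{A_k}$ is within $1/k$ of $\MM$, where $A_k=\bigcup_{n\in L_k}H_n$. Let $L$ be infinite and almost included in every $L_k$, and put $A=\bigcup_{n\in L}H_n$. Then $TP_A=TP_{A_k}P_A$ for all $k$, so $TP_A$ belongs to the closed algebra $\MM$.
\end{proof}

\section{Global liftings under OCA}\label{sec:global}

In this section we assume OCA and fix $\e>0$ and an operator $T$ with $\|T\|\le1$. Let $\I$ be the ideal from \ref{nonmeager}. For $A\in\I$ fix a $c_0$-matrix $R^A=(r^A_{ij})$ with $[R^A]=TP_A$ and with rows of norm at most $2$. By \ref{hump},
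\begin{equation}\label{coherent}
\|(R^A-R^B)|(\N\times(A\cap B))\|_*=0\qquad(A,B\in\I).
\end{equation}
For $W\subseteq\N^2$ write $W_A=W\cap(\N\times A)$.

\subsection{Gluing on one band}
The idea of counting conflicts between local liftings, which makes MA unnecessary, comes from \cite{DFV}. The auxiliary coordinate in the graph below is a device of Moore \cite{M}, refined in \cite{DFV}.

\begin{lemma}\label{oneband}
For every band $W$ there is a matrix $Q^W$, with rows of norm at most $2$, such that $\|(Q^W-R^A)|W_A\|_*\le5\e$ for all $A\in\I$.
\end{lemma}
\begin{proof}
We may assume that $W=\bigcup_nI_n\times\hat I_n$ as in \ref{bands}(2). Say that $A,B\in\I$ conflict at $n$ if
$$\sum_{j\in\hat I_n\cap A\cap B}|r^A_{ij}-r^B_{ij}|>4\e\quad\text{for some }i\in I_n.$$

\textsc{Claim:} $\I$ is a countable union of sets $\mathcal Y$, for each of which there is $L\in\N$ such that any two members of $\mathcal Y$ conflict at fewer than $L$ integers.

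Let $m$ be given by \ref{local} for $\e$. Put $L_k=5\sum_{l\le k}2^{(m+1)l}$ and let $\Sigma=\prod_k([\N]^{L_k}\times2)$, a product of countable discrete spaces. Topologize $\I$ by identifying $A$ with $(A,R^A)$, matrices carrying the topology of entrywise convergence. Join $(A,\sigma)$ and $(B,\tau)$ in $\I\times\Sigma$ if $\sigma\ne\tau$, their values at the first difference are $(\Gamma,0)$ and $(\Gamma,1)$ in some order for some $\Gamma$, and $A,B$ conflict at every $n\in\Gamma$. This graph is open.

Suppose that $\mathcal H$ is an uncountable clique. Its members have distinct second coordinates. In the tree of their initial segments each node has at most two immediate successors, so there are at most $2^k$ nodes of length $k$. A splitting node $u$ of length $k$ determines a set $\Gamma_u$ of size $L_k$. For all such $u$ and all $s\in(2^k)^m$, choose $n(u,s)\in\Gamma_u$ so that any two of the chosen integers differ by at least $3$. This can be done level by level, since each choice excludes at most five integers. The sets
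$$J_s=\bigcup\{\hat I_{n(u,s)}:u\text{ is a splitting node of length }k\},\qquad s\in(2^k)^m,$$
form an $m$-system. By \ref{local} there are $x\in(2^\N)^m$ and a $c_0$-matrix $R$ such that $\|TP_C-[R]\|\le\e$, where $C=A(x)$.

For each $(A,\sigma)\in\mathcal H$ the rows of $(R-R^A)|(\N\times(A\cap C))$ have norm at most $2\e$ from some $i_0$ on. Uncountably many members have the same $i_0$. Only finitely many of the intervals $I_{n(u,s)}$ meet $i_0$. Hence two of these members, $(A,\sigma)$ and $(B,\tau)$, split at a node $u$, of length $k$ say, such that $I_n\cap i_0=\emptyset$ for $n=n(u,(x_1|k,\dots,x_m|k))$. As $\hat I_n\subseteq C$, the sets $A$ and $B$ do not conflict at $n$. But $n\in\Gamma_u$, a contradiction.

So $\I\times\Sigma$ is the union of independent sets $\mathcal X_l$, $l\in\N$. Let $\mathcal Y_{l,u}$ consist of those $A$ for which $\{\sigma:(A,\sigma)\in\mathcal X_l\}$ is dense among the extensions of the finite sequence $u$. These sets cover $\I$ by the Baire category theorem. Suppose that $A,B\in\mathcal Y_{l,u}$ conflict at all points of a set $\Gamma$ of size $L_{|u|}$. Choosing suitable extensions of $u^\frown(\Gamma,0)$ and $u^\frown(\Gamma,1)$, we get an edge inside $\mathcal X_l$. This proves the claim.

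Since $\I$ is nonmeager, one of the sets $\mathcal Y$ is nonmeager. It is then somewhere dense, so there are $n_0$ and sets $A_p\in\mathcal Y$ with $[n_0,p)\subseteq A_p$ for all $p$. Let $Q^W=(q_{ij})$ be the entrywise limit of a subsequence of $(R^{A_p})$. Its rows have norm at most $2$. For $A\in\I$ put
$$d_n(A)=\max_{i\in I_n}\sum_{j\in\hat I_n\cap A}|q_{ij}-r^A_{ij}|.$$
If $A\in\mathcal Y$, then $d_n(A)\le4\e$ for almost all $n$, as otherwise $A$ would have $L$ conflicts with some $A_p$.

Suppose that $B\in\I$ and $d_n(B)>5\e$ for infinitely many $n$. The sets which include $\hat I_n$ for infinitely many of these $n$ form a comeager family, so one of them, $A$, is in $\mathcal Y$. By \eqref{coherent} we get $d_n(A)>4\e$ for infinitely many $n$, which is impossible.
\end{proof}

\subsection{Gluing the bands}
We begin with a version of the usual OCA argument for coherent families indexed by $\N^\N$ (cf.\ \cite[\S8]{T}).

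\begin{lemma}\label{allbands}
There is a matrix $R$ such that $\|(R-R^A)|W_A\|_*\le27\e$ for every band $W$ and every $A\in\I$.
\end{lemma}
\begin{proof}
For any bands $W,W'$ the matrix $(Q^W-Q^{W'})|(W\cap W')$ is a $c_0$-matrix. By \ref{oneband} and the last assertion of \ref{hump},
\begin{equation}\label{ten}
\|(Q^W-Q^{W'})|(W\cap W')\|_*\le10\e.
\end{equation}
Join $W$ and $W'$ if some row of this matrix has norm greater than $22\e$. The graph is open when $W$ is identified with $(W,Q^W)$.

Given $\omega_1$ bands, take a band $W'$ which almost includes each of them. For each $W$ in the family, \eqref{ten} shows that the rows of $(Q^W-Q^{W'})|W$ have norm at most $11\e$ from some $i_0$ on. As $\ell_1$ is separable, two members have the same $i_0$ and have the first $i_0$ rows of $Q^W$ within $\e$ of each other. They are not joined. So there is no uncountable clique, and the bands form a countable union of independent sets. By \ref{bands}(3) one of these sets, $\mathcal Z$, is cofinal under almost inclusion.

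There is $n_0$ such that every square $[n_0,p)^2$ is included in some $W_p\in\mathcal Z$. Otherwise we could choose finite sets $b_n\subseteq[n,\infty)^2$ included in no member of $\mathcal Z$, and the band $\bigcup_nb_n$ would contradict cofinality. Let $R$ be the entrywise limit of a subsequence of $(Q^{W_p})$. For $W\in\mathcal Z$, independence implies that all rows of $(R-Q^W)|(W\cap[n_0,\infty)^2)$ have norm at most $22\e$. Since $W\setminus[n_0,\infty)^2$ is finite, the conclusion holds for $W\in\mathcal Z$. By cofinality it holds for all bands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\|T\|\le1$. Let $R$ be as in \ref{allbands}. We claim that there is $n_0$ with $\limsup_i\|r_i|[n_0,n)\|\le28\e$ for all $n$. Otherwise there are disjoint finite intervals $b_k$ with $\limsup_i\|r_i|b_k\|>28\e$, and we may assume that their union $A$ is in $\I$. Choose increasing $i_k$ such that $\|r_{i_k}|b_k\|>28\e$ and $\|r^A_{i_k}|b_k\|<\e/2$. The band $\bigcup_k\{i_k\}\times b_k$ contradicts \ref{allbands}.

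Thus \ref{bands}(4) gives a $c_0$-matrix $R_2$ with $\|(R-R_2)|W\|_*\le28\e$ for every band $W$. Hence $\|(R_2-R^A)|W_A\|_*\le55\e$ for all bands $W$ and all $A\in\I$. Put $M_\e=[R_2]$. Applying \ref{bands}(1) to $R_2-R^A$, we get
$$\|(T-M_\e)P_A\|\le55\e\quad\text{for all }A\in\I.$$
The ideal $\I$ does not depend on $\e$, so $\|M_\e-M_{\e'}\|\le55(\e+\e')$ by \ref{hump}. As $\e\to0$, the operators $M_\e$ converge to some $M\in\MM$, and $\I\subseteq\Null(T-M)$. Uniqueness and the norm estimate follow from \ref{negligible}.
\end{proof}

\section{Trivialization and the structure of operators on $\X$}\label{sec:applications}

\subsection{Trivialization, fountains and funnels}
Let $F\subseteq\N^*$ be closed and nowhere dense, and let $A,B$ be infinite. In the terminology of \cite{KR}, the pair $(F,B^*)$ is a fountain for $T$ if $\mu_y$ is concentrated on $F$ for all $y\in B^*$. Such an $F$ exists exactly when $P_BT$ is locally null \cite[Proposition 3.12]{KR}. The pair $(A^*,F)$ is a funnel if for every infinite $A'\subseteq A$ there is $y\in F$ with $|\mu_y|(A'^*)>0$.

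\begin{lemma}[OCA]\label{columns}
For every operator $T$ and infinite $A$ there is an infinite $A_1\subseteq A$ such that $TP_{A_1}=[R]$, where the columns of $R$ have pairwise disjoint finite supports and those outside $A_1$ are zero.
\end{lemma}
\begin{proof}
Shrinking $A$, assume that $TP_A$ is given by a matrix supported by a band. Each column support is finite and meets only finitely many others, so we can thin out $A$ as required.
\end{proof}

\begin{theorem}[OCA]\label{trivial}
Let $T$ be an operator on $\X$.
\begin{enumerate}
\item $T$ is somewhere trivial if, and only if, it is not locally null.
\item $T$ is right-locally trivial if, and only if, $TP_A\ne0$ for all infinite $A$. In particular, every injective operator is right-locally trivial.
\item $T$ is left-locally trivial if, and only if, $P_BT$ is not locally null for any infinite $B$, that is, $T$ has no fountain.
\end{enumerate}
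\end{theorem}
\begin{proof}
Suppose that $A$ is infinite and $TP_{A'}\ne0$ for all infinite $A'\subseteq A$. Take $A_1$ and $R$ from \ref{columns}. Each row of $R$ has at most one nonzero entry, and $\|R\|_*>0$. So there are distinct rows $i_n$ and distinct columns $j_n\in A_1$ with $r_{i_nj_n}\to r\ne0$. The bijection $i_n\mapsto j_n$ shows that $T$ is trivial on $(\{j_n:n\in\N\},\{i_n:n\in\N\})$. Conversely, if $T$ is trivial on $(A,B)$, then $P_BTP_{A'}\neq0$ for all infinite $A'\subseteq A$. This proves (1) and (2). For (3) apply (1) to $P_BT$, noting that if $P_BT$ is trivial on $(A,B_1)$, then $B_1\setminus B$ is finite.
\end{proof}

Thus the hypothesis on funnels in \cite{KR} is superfluous. The hypothesis on fountains cannot be dropped under any consistent axioms:

\begin{example}\label{example}
There is a matrix automorphism of $\X$ which has a fountain and a funnel. In particular, it is not left-locally trivial.
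\end{example}
\begin{proof}
Partition $\N$ into intervals $I_n$ of length $n+2$. Let $e_n=\min I_n$ and $B=\{e_n:n\in\N\}$, and let $a_n(f)$ be the average of $f$ over $I_n\setminus\{e_n\}$. Put
$$(Rf)(e_n)=a_n(f),\qquad(Rf)(j)=f(j)-f(e_n)\quad(j\in I_n\setminus\{e_n\}).$$
If $g=Rf$, then $f(e_n)=g(e_n)-a_n(g)$ and $f(j)=g(j)+f(e_n)$. So $T=[R]$ is an automorphism. Every infinite set has an infinite subset $A$ meeting each $I_n$ at most once, and then $P_BTP_A=0$. Hence $T$ has a fountain.

Let $F$ consist of the ultrafilters containing every $D$ with $|D\cap I_n|/|I_n|\to1$. It is closed and misses $A^*$ for all $A$ as above, so it is nowhere dense. For infinite $B'\subseteq B$, some $y\in F$ contains $\bigcup_{e_n\in B'}I_n\setminus B$, and then $\mu_y(B'^*)=-1$. So $(B^*,F)$ is a funnel.
\end{proof}

\subsection{Ideals of operators and subspaces}
An operator fixes a copy of $Y$ if it is bounded below on a subspace isomorphic to $Y$.

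\begin{theorem}[OCA]\label{ideal}
For an operator $T$ on $\X$ the following are equivalent:
\begin{enumerate}
\item $T$ is not negligible;
\item the identity of $\X$ factors through $T$;
\item $T$ fixes a copy of $\X$.
\end{enumerate}
The set $\NN$ is the unique maximal two-sided ideal of $\mathcal B(\X)$, and the quotient is isometrically isomorphic to $\mathcal B(c_0)/\mathcal K(c_0)$. Every copy of $\X$ in $\X$ contains a further copy which is complemented in $\X$.
\end{theorem}
\begin{proof}
By \ref{main} and \ref{negligible}, $\NN$ is a closed two-sided ideal and the quotient is isometrically isomorphic to $\MM$.

Assume (1), so that $T=[R]+S$ with $S\in\NN$ and $\|R\|_*>0$. Take $i_n,H_n$ from \ref{hump}, passing to a subsequence so that $\bigcup_nH_n\in\Null(S)$. Define
$$U[f]=\Big[\sum_nf(n)\,\chi_{H_n}\operatorname{sgn}r_{i_n}\Big],\qquad V[g]=\|R\|_*^{-1}[(g(i_n))_n],$$
where the sum is pointwise. Then $VTU$ is the identity, which gives (2). Clearly (2) implies (3). If (3) holds, then $TJ$ is injective for some operator $J$ on $\X$. So $TJ\notin\NN$, and hence $T\notin\NN$.

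By (2), every proper two-sided ideal is included in $\NN$. Finally, if $T$ is an isomorphic embedding and $VTU$ is the identity, then $TUV$ is a projection onto a copy of $\X$ inside the range of $T$.
\end{proof}

\begin{corollary}[OCA]\label{sum}
$\ell_\infty(\X)$ does not embed isomorphically into $\X$. Consequently $\X$ is not isomorphic to $\ell_\infty(Y)$ for any Banach space $Y$.
\end{corollary}
\begin{proof}
Partition $\N$ into infinite sets $C_n$ and define $\pi:\X\to\ell_\infty(\X)$ by $\pi[f]=(P_{C_n}[f])_n$. Suppose that $J:\ell_\infty(\X)\to\X$ satisfies $\|Jz\|\ge\|z\|$ for all $z$, and write $J\pi=[R]+S$ with $S\in\NN$. Each $C_n$ has an infinite subset in $\Null(S)$, so $\|[R]P_{C_n}\|\ge1$. Choose increasing $i_n$ and finite $H_n\subseteq C_n$ with $\|r_{i_n}|H_n\|>1/2$. Some union $A$ of infinitely many $H_n$ is in $\Null(S)$. Then $\|J\pi P_A\|=\|[R]P_A\|\ge1/2$, although $\pi P_A=0$. The second assertion follows since $\ell_\infty(\ell_\infty(Y))\equiv\ell_\infty(Y)$.
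\end{proof}

An ideal is c.c.c.\ over Fin if it meets every uncountable almost disjoint family. Such ideals are nonmeager. A closed $F\subseteq\N^*$ is c.c.c.\ over Fin if the ideal $\{A:A^*\cap F=\emptyset\}$ is.

\begin{corollary}[OCA]\label{funnels}
If $(F,B^*)$ is a fountain for an automorphism, or $(A^*,F)$ is a funnel for any operator, then $F$ is not c.c.c.\ over Fin.
\end{corollary}
\begin{proof}
In the first case, if $F$ were c.c.c.\ over Fin, then $P_BT$ would be negligible. So would $P_B=P_BTT^{-1}$, which is false. In the second case take $A_1$ from \ref{columns} and let $E_j$ be the column supports. For every infinite $A'\subseteq A_1$ the set $(\bigcup_{j\in A'}E_j)^*$ meets $F$. Now let $A'$ range over an uncountable almost disjoint family.
\end{proof}

\subsection{Negligible operators under OCA+MA}
The following lemma is a variant of the theorem of Koszmider and Rojek \cite{KRo} on extending operators defined on copies of $c_0(\omega_1)$. We include a proof because we need a uniform bound.

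\begin{lemma}[$\mathrm{MA}_{\omega_1}$]\label{forcing}
Let $(A_\xi)_{\xi<\omega_1}$ be almost disjoint infinite sets and let $V:c_0(\omega_1)\to\X$ have norm at most $1$. There is $U\in\MM$ such that $\|U\|\le4$ and $U[\chi_{A_\xi}]=Ve_\xi$ for all $\xi$.
\end{lemma}
\begin{proof}
Let $f_\xi$ be a rational-valued representative of $Ve_\xi$. For finite $a\subseteq\omega_1$ we have $\limsup_i\sum_{\xi\in a}|f_\xi(i)|\le1$. A condition is a tuple $(u_0,\dots,u_{n-1};a)$ such that each $u_i$ is a rational row of norm at most $4$ with finite support in $[i,\infty)$, the set $a\subseteq\omega_1$ is finite, and $\sum_{\xi\in a}|f_\xi(i)|\le2$ for $i\ge n$. An extension may enlarge $a$ and append rows. The new rows must satisfy
$$\sum_{j\in A_\xi}u_i(j)=f_\xi(i)$$
for all $\xi$ in the old set $a$.

For any finite $b$, these equations for $\xi\in b$ have a solution of norm $\sum_{\xi\in b}|f_\xi(i)|$: place $f_\xi(i)$ at a point of $A_\xi\setminus i$ outside the other sets indexed by $b$. Hence two conditions with the same rows and with sets $a,a'$ are compatible: append such rows for $b=a\cup a'$ until the sums over $b$ stay below $2$. So the forcing is c.c.c. In the same way, the conditions with $\xi\in a$ and $n\ge k$ are dense for all $\xi$ and $k$. A filter meeting these sets gives the matrix of $U$.
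\end{proof}

\begin{theorem}[OCA+MA]\label{ma}
For an operator $S$ on $\X$ the following are equivalent:
\begin{enumerate}
\item $S$ is negligible;
\item for every operator $V:c_0(\omega_1)\to\X$ we have $SVe_\xi=0$ for all but countably many $\xi$;
\item $\Null(S)$ is c.c.c.\ over Fin;
\item $S$ fixes no copy of $c_0(\omega_1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that (1) holds and (2) fails. We may assume that $\|S\|\le1/4$, $\|V\|\le1$ and $\|SVe_\xi\|>2\e>0$ for all $\xi$. Take $m$ from \ref{local}, an $m$-system of nonempty sets, and $Z\subseteq2^\N$ of size $\omega_1$. Enumerate $\{A(x):x\in Z^m\}$ as $(A_\xi)_{\xi<\omega_1}$ and take $U$ from \ref{forcing}. By \ref{local} there are $\xi$ and $M\in\MM$ with $\|SUP_{A_\xi}-M\|\le\e$. By \ref{negligible}, $SUP_{A_\xi}$ is negligible and $\|M\|\le\e$. Hence $\|SVe_\xi\|\le2\e$, a contradiction.

Norm one vectors with almost disjoint supports are isometrically equivalent to the unit vectors of a space $c_0(\Gamma)$, so (2) implies (3). Clearly (2) implies (4), and (3) implies (1). Finally, (4) implies (1) by \ref{ideal}, since $\X$ contains $c_0(\omega_1)$.
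\end{proof}

\begin{corollary}[OCA+MA]\label{extension}
Suppose that $F\subseteq\N^*$ is closed and c.c.c.\ over Fin, and that there is an operator $E:C(F)\to C(\N^*)$ with $(Eh)|F=h$ for all $h$. Then $F$ is c.c.c.
\end{corollary}
\begin{proof}
The projection $h\mapsto E(h|F)$ is negligible and fixes a copy of $C(F)$. If $F$ is not c.c.c., then $C(F)$ contains $c_0(\omega_1)$, contrary to \ref{ma}.
\end{proof}

\section{Open problems and final remarks}\label{sec:problems}

Theorem \ref{main} describes all operators modulo $\NN$, but it says little about the inner structure of $\NN$. In particular, we do not decide whether under OCA the space $\X$ is primary, or whether every copy of $\X$ in itself is complemented (Problem 7.8 of \cite{KR}). Since $\X$ is not injective, Theorem \ref{ideal} shows that under OCA every operator on $\X$ which factors through an injective Banach space is negligible.

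\begin{problem}
Does OCA+MA imply that every negligible operator factors through an injective Banach space?
\end{problem}

Martin's Axiom entered our arguments only through Lemma \ref{forcing}.

\begin{problem}
Does Theorem \ref{ma} follow from OCA alone?
\end{problem}

\end{document}
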